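# Givental's conjecture holds for complex surfaces and fails in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Givental conjectured that a generic Lagrangian map of a surface has no singularities except double points and open Whitney umbrellas. This was known for maps of corank at most one. We prove the holomorphic form of the conjecture for all maps of Stein surfaces, with no rank or finiteness hypothesis. We also show that every finite frontal surface germ has a stabilisation. In dimension three the analogous statement is false, even for real $C^\infty$ maps: there is an open set of Lagrangian maps all of which have a point of corank at least two.

## 1. Introduction

Let $\mathbb K=\mathbb R$ or $\mathbb C$, and let $\Sigma$ be an $n$-manifold. A map $f=(q,p):\Sigma\to\mathbb K^{2n}$ is *isotropic* (or Lagrangian) if $p\,dq=\sum p_i\,dq_i$ is closed. A map $(q,p,z)$ is *Legendrian* if $dz=p\,dq$. Its projection $g=(q,z)$ is then a *frontal*, and it is a *wave front* if $f$ is an immersion.

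The generic singularities of wave fronts in low dimensions were classified by Arnold and Zakalyukin [AGV]. Saji [S] gave criteria for the first ones of corank two, the $D_4^\pm$ points. This theory uses generating families, which require $f$ to be an immersion. Without that assumption, even the list of generic singularities has been unknown.

**Previous results.** Givental [Gi] found the *open Whitney umbrella*
$$(q,p)=(x,\ y^2,\ y^3,\ \tfrac32xy).$$
He proved that it persists under isotropic perturbation, and conjectured that maps with only such singularities are dense among isotropic maps of surfaces. Ishikawa [I1] proved density among maps of corank at most one, and developed their stability theory in all dimensions [I2, I3]. Muñoz-Cabello, Nuño-Ballesteros and Oset Sinha [MNO1, MNO2] built the holomorphic deformation theory of frontals on this work, including stabilisations of corank-one surface germs of finite codimension. General position for holomorphic Legendrian curves is proved in [AFL].

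The results for $n\ge2$ all assume that $f$ has corank at most one. In that case the isotropy equation can be solved by a quadrature. At a point of corank two its linearisation is not surjective, and the usual transversality arguments do not apply.

**New results.** Call an isotropic map of a surface *generic* if its multigerm along each nonempty fibre is an immersed sheet, two transverse immersed sheets, or an open Whitney umbrella. Call a Legendrian map *generic* if, in addition, each such multigerm of $g$ is one of the following:

- at most three smooth sheets in general position;
- a cuspidal edge, possibly with one smooth sheet transverse to the edge;
- a swallowtail;
- a cuspidal cross cap $(x,y^2,xy^3)$.

**Theorem A.** *Let $\Sigma$ be a connected Stein surface. Every holomorphic isotropic map $\Sigma\to\mathbb C^4$ is a limit, uniformly on compact sets, of generic ones. The same holds for holomorphic Legendrian maps $\Sigma\to\mathbb C^5$.*

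**Theorem B.** *Every holomorphic Legendrian germ $(\mathbb C^2,0)\to\mathbb C^5$ with finite frontal has a holomorphic one-parameter Legendrian deformation whose members for small $t\neq0$ are generic on a fixed ball. The same holds for finite isotropic germs $(\mathbb C^2,0)\to\mathbb C^4$.*

In particular, the known list of stable finite frontal surface germs is complete without any corank hypothesis.

**Theorem C.** *For every $n\ge3$ there is a real-analytic isotropic map $F$ from a closed $n$-ball to $\mathbb R^{2n}$ such that every $C^\infty$ isotropic map sufficiently $C^\infty$-close to $F$ has a point of corank at least two.*

For $n\geq4$ this is to be expected, since a product of two umbrellas has corank two. The content is the case $n=3$.

Givental's original conjecture concerns real $C^\infty$ surfaces. **We do not settle that case**; see the end of Section 4.

**Method.** For fixed $q$, the equation $dz=p\,dq$ is linear in $(p,z)$, and its cokernel has some finite dimension $c(q)$. We compare $j$ with the codimension of the locus $\{c\ge j\}$ in the space of maps $q$. For surfaces the codimension always exceeds $j$. In dimension three it can be smaller than $j$.

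## 2. Reduction to finite dimensions

For a holomorphic map $q:\Sigma\to\mathbb C^n$ and a point $P\in\Sigma$, put
$$M(p,z)=dz-p\,dq,\qquad C(q,P)=\Omega^1_P/M(\mathcal O_P^{n+1}),\qquad c(q,P)=\dim C(q,P).$$
Let $c^{(m)}(q,P)$ be the dimension of $\Omega_P^1/(\operatorname{im}M+\mathfrak m_P^m\Omega^1_P)$. The condition $c^{(m)}\ge i$ is a closed algebraic condition on the $m$-jet of $q$. We need two elementary facts.

**(2.1)** If $(q,p)$ has corank at most one at $P$, then $\Omega^1_P=\operatorname{im}M+\sum\mathcal O_P\,dp_i$.

Indeed, $n-1$ of its components extend to coordinates $x_1,\dots,x_{n-1},y$, and $h\,dy\equiv d\int h\,dy$ modulo the $dx_i$. The same argument works for formal series.

**(2.2)** If $q$ has finite multiplicity $\mu$ at $P$ and $c=c(q,P)$ is finite, then $c^{(m)}=c$ for $m\ge\mu c$.

Indeed, $\operatorname{im}M$ is a $q^*\mathcal O$-submodule. By Nakayama's lemma it contains $(q^*\mathfrak m)^c\Omega^1_P\supset\mathfrak m_P^{\mu c}\Omega^1_P$.

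Now let $\Sigma$ be Stein and let $q_s$ be a holomorphic family, with $s$ in a ball $S$ centred at $0$. Forms and differential operators are taken along $\Sigma$, with coefficients holomorphic in $(P,s)$. Let $\mathcal K_e$ be the sheaf of functions $h$ on $\Sigma\times S$ such that, locally,
$$M\circ G=h\cdot\mathrm{id}$$
for some linear differential operator $G:\Omega^1\to\mathcal O^{n+1}$ of order at most $e$. The use of differential right inverses follows an idea of Gromov [Gr, §2.3.8].

**Lemma 1.** *The sheaf $\mathcal K_e$ is a coherent ideal, and each of its global sections admits a global $G$. It is the unit ideal at $(P,s)$ if $q_s$ has corank at most one and multiplicity at most $e+1$ at $P$.*

*Proof.* Operators of bounded order form a locally free $\mathcal O$-module under composition on the right with multiplication by functions. The maps $G\mapsto M\circ G$ and $h\mapsto h\cdot\mathrm{id}$ are linear for this structure. Coherence follows, and Cartan's Theorem B gives the global $G$.

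For the last assertion, choose coordinates with $q_s=(x_1,\dots,x_{n-1},q_n)$ and put $J=\partial_yq_n$. Some $y$-derivative $J^{(l)}$ with $l\le e$ is a unit. Given $\beta=\sum\beta_i\,dx_i+\gamma\,dy$, set $v=\gamma/J^{(l)}$ and
$$z=\sum_{i<l}(-1)^iJ^{(l-1-i)}v^{(i)},\qquad p_n=(-1)^{l-1}v^{(l)},\qquad p_i=\partial_{x_i}z-p_n\partial_{x_i}q_n-\beta_i\quad(i<n).$$
Then $M(p,z)=\beta$. ∎

**Lemma 2.** *Let $U\Subset\Sigma$ be a Stein open set. Suppose that $q_0$ has discrete fibres and no point of corank at least two on $\partial U$. Put $c(s)=\sum_{P\in U}c(q_s,P)$. After shrinking $S$, the following hold.*

1. *There is a coherent sheaf $\mathcal C$ on $S$ with stalks $\bigoplus_{P\in U}(\operatorname{coker}M)_{(P,s)}$ and fibres $\bigoplus_{P\in U} C(q_s,P)$. In particular $d=c(0)$ is finite.*
2. *A form on $U\times S$ with zero class in $\mathcal C$ equals $Mu$ for some $u$ holomorphic on $U\times S$.*
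3. *The sheaf $\mathcal C$ is generated by forms $\alpha=(\alpha_1,\dots,\alpha_d)$, with a holomorphic $d\times r$ presentation matrix $A(s)$ of rank $d-c(s)$. There are $u_k$, holomorphic on $U\times S$ and linear in $k\in\mathbb C^r$, with*
$$Mu_k=\alpha\cdot A(s)k.\tag{2.3}$$

*Proof.* For small $s$ the multiplicities of $q_s$ on $\overline U$ are bounded. So for large $e$, the zero set of $\mathcal K=\mathcal K_e$ in $\overline U\times S$ consists of points of corank at least two. After shrinking $S$ it misses $\partial U\times S$. It is therefore proper over $S$, and hence finite over $S$ because $U$ is Stein.

We may assume that finitely many global sections $h_i$ generate $\mathcal K$ on $U\times S$. Let $G_i$ be the corresponding operators. The operator $M$ induces an $\mathcal O_S$-linear map between the direct images on $S$ of $(\mathcal O/\mathcal K^2)^{n+1}$ and $\Omega^1/\mathcal K\Omega^1$. Both direct images are coherent. Let $\mathcal C$ be the cokernel. Since $\mathcal K\Omega^1\subset\operatorname{im}M$, statement 1 holds.

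By Theorem B, a form with zero class can be written as $Mu+\sum h_i\beta_i=M(u+\sum G_i\beta_i)$. This proves statement 2. Statement 3 follows from Nakayama's lemma, coherence and statement 2. ∎

## 3. The key inequality

Use coordinates $(x,y,\tau)$ with $\tau\in\mathbb C^{n-2}$, and write $\{a,b\}=a_xb_y-a_yb_x$.

**Lemma 3.** *For every germ $q=(q_1,q_2,\tau)$ and every $m$,*
$$c^{(m)}(q,0)\le\dim\mathcal O/\big(\partial_yq_1,\ \partial_yq_2,\ \partial_y\{q_1,q_2\}\big).$$

*Proof.* Send a form $\beta$ to the coefficient of $dx\wedge dy$ in $d\beta$. This map is onto $\mathcal O$, with kernel $d\mathcal O+\mathcal O\,d\tau$. Hence $c^{(m)}$ is the codimension in $\mathcal O$ of
$$L=\{\mathcal O,q_1\}+\{\mathcal O,q_2\}+\mathfrak m^{m-1}.$$
By the Jacobi identity, $L$ contains $\{\mathcal O,h\}$ for each of the three functions $h=q_1,\ q_2,\ \{q_1,q_2\}$.

For $\lambda\neq0$, the subspace $e^{-\lambda x}L$ has codimension $c^{(m)}$ and contains $\mathfrak m^{m-1}$. For every $\phi\in\mathcal O$ it also contains
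$$\lambda^{-1}e^{-\lambda x}\{e^{\lambda x}\phi,h\}=\phi\,h_y+\lambda^{-1}\{\phi,h\}.$$
Let $\lambda\to\infty$ and take a limit in the Grassmannian of $\mathcal O/\mathfrak m^{m-1}$. The limit has codimension $c^{(m)}$ and contains the ideal in the statement. ∎

This inequality is in the spirit of the bounds on Poisson traces of Etingof and Schedler [ES]. It replaces a differential cokernel by an ideal, so we can use the following theorem.

**Briançon's theorem [B].** *The ideals of colength $i\geq1$ in $\mathbb C\{x,y\}$ form a variety of dimension $i-1$.*

## 4. Proof of Theorems A and B

We use the standard Sard–Baire form of transversality. Suppose a holomorphic map depends affinely and continuously on a parameter in a Fréchet space, and its value at each point can be prescribed arbitrarily. Then it is transverse to a given submanifold for a residual set of parameters.

Linear symplectic maps of $\mathbb C^4$ lift to contact automorphisms of $\mathbb C^5$. So in an approximation argument we may apply one and later undo it, as long as genericity of $g$ is not yet required.

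### 4.1. Making the fibres discrete

**Lemma 4.** *Every isotropic or Legendrian map of $\Sigma$ is a limit of such maps for which $q$ has discrete fibres.*

*Proof.* If $f$ is constant, perturb $q$ to a nonconstant map and keep $p$ constant.

If $f$ has generic rank one, we may assume that $q_1$ is nonconstant. Then $b\,dq_2=a\,dq_1$ for some $a,b\in\mathcal O(\Sigma)$ with $b\ne0$. Choose $\phi$ with $d(\phi b)\wedge dq_1\not\equiv0$, and add $\varepsilon\phi\cdot(-a,b)$ to $p$. This preserves $p\,dq$ and raises the generic rank to two.

So assume that $f$ has generic rank two. After a small linear symplectic perturbation, both $q$ and $p$ have generic rank two. By the symmetry $(q,p,z)\mapsto(p,-q,z-p\cdot q)$, it suffices to make the fibres of $p$ discrete.

Let $\Gamma$ be the critical curve of $q$, and let
$$\mathcal I=\{h:\ h\Omega^1+\mathcal O\,dh\subset\mathcal O\,dq_1+\mathcal O\,dq_2\}.$$
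With $\mathcal W=\Omega^1/(\mathcal O\,dq_1+\mathcal O\,dq_2)$, this is the kernel of the $\mathcal O$-linear map $d:\operatorname{Ann}\mathcal W\to\mathcal W$. It is thus a coherent ideal, equal to $\mathcal O$ off $\Gamma$. For $h\in\mathcal I(\Sigma)$ define $\nabla h$ by $dh=\nabla h\,dq$. The map $h\mapsto\nabla h$ is continuous by the closed graph theorem. We perturb $(p,z)$ to $(p+\nabla h,z+h)$.

Off $\Gamma$, the map $p+\nabla h$ is locally the gradient, in the coordinates $q$, of a function whose jets can be prescribed arbitrarily. Non-isolated critical points have infinite codimension. So for residual $h$ the fibres of $p+\nabla h$ are discrete off $\Gamma$.

By Baire's theorem it remains to find, for each component $\Gamma_0$ of $\Gamma$, some $h$ with $\nabla h$ nonconstant on $\Gamma_0$. Choose a global section $h$ generating $\mathcal I$ at a general point of $\Gamma_0$, and coordinates there with $h=y^e$, $e\ge1$. The first-order operator $\phi\mapsto\nabla(\phi h)$ has holomorphic coefficients $\nabla h$, $h\nabla x$ and $h\nabla y$.

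Suppose all its values were constant on $\Gamma_0$. Global functions realise all 2-jets, so these three coefficients would vanish on $y=0$. Then $y^{e-1}\Omega^1$ and $e\,y^{e-2}dy$ would lie in $\mathcal O\,dq_1+\mathcal O\,dq_2$. This gives $e\ge2$ and $y^{e-1}\in\mathcal I$, a contradiction. ∎

### 4.2. General position over folds and cusps

Call $q:\Sigma\to\mathbb C^2$ *excellent* if it satisfies two conditions:

- its critical points are folds $(x,y^2)$ or cusps $(x,y^3+xy)$;
- each fibre contains at most one critical point, or exactly two folds whose critical value curves are transverse.

For excellent $q$, Lemma 1 gives a global $G$ with $MG=\mathrm{id}$. Then $\Pi=\mathrm{id}-GM$ is a differential operator projecting onto $\ker M$.

**Lemma 5.** *Let $(q,p,z)$ be Legendrian with $q$ excellent. For residual $v\in\mathcal O(\Sigma)^3$, adding $\Pi v$ to $(p,z)$ gives a generic map. The same holds for isotropic maps, ignoring $z$.*

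*Proof.* At a critical point, in the normal coordinates above, put $b=\partial_yp_2$. Consider tuples of distinct points $P_1,\dots,P_l$ in one fibre of $q$, with $l\le4$ and with prescribed types. They form a manifold of dimension $2-\#\text{folds}-2\,\#\text{cusps}$. On it consider the functions
$$z(P_i)-z(P_1),\qquad p(P_i)-p(P_1)\quad(i>1),\qquad b(P_i)\quad(P_i\text{ critical}).$$

Local solutions of $M=0$ vary these values independently. Affine functions of $q$ change $z$ and $p$ arbitrarily at a point, without changing $b$. The solutions with $z=y^3$ at a fold and $z=\frac34y^4+\frac12xy^2$ at a cusp have $b\neq0$. Since $\Pi$ fixes local solutions, their jets at finitely many points are realised by global solutions $\Pi v$. So for residual $v$, every subcollection of these functions vanishes transversally.

At a cusp we get $b\ne0$. Thus $f$ is a Lagrangian immersion with an $A_3$ projection, and $g$ is a swallowtail [AGV].

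At a fold we have $z=\zeta_0(x,y^2)+y^3\zeta_1(x,y^2)$ and $b=\frac32\zeta_1(x,0)$. Subtract $\zeta_0(q)$ from $z$. If $b\ne0$, then $f$ is an immersion and $g$ is a cuspidal edge. At a simple zero of $b$, take $\zeta_1$ as the first base coordinate. Then $g$ becomes $(x,y^2,xy^3)$ and $f$ becomes the open umbrella.

Finally, counting dimensions in the remaining transversality conditions leaves exactly the multigerms in the definition of generic. ∎

### 4.3. Removing the points of rank zero

We now prove Theorem A. By Lemma 4 we may assume that $q$ has discrete fibres, so its points of rank zero are isolated. Embed $\Sigma$ properly in some $\mathbb C^L$. Given a compact set $K$, let $U\supset K$ be the intersection of $\Sigma$ with a ball whose boundary contains no such point. Then $U$ is Stein and Runge. Let $d=\sum_{P\in U}c(q,P)$.

Put $q_s=q+s$, where $s$ runs over pairs of polynomials of bounded degree. Take the degree large enough to realise all $(d+3)$-jets at any $d+3$ points. By multijet transversality, $q_s$ is excellent on all of $\Sigma$ for almost every $s$. Apply Lemma 2 to this family.

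**Claim.** *For $j\ge1$, the set $S_j=\{s:c(s)=j\}$ has codimension at least $j+1$.*

Let $s\in S_j$, so that $j\le d$. Let $P_1,\dots,P_l$ be the points where $j_i=c(q_s,P_i)$ is positive. By Lemma 1, $dq_s(P_i)=0$. Use coordinates $(x,y)$ from a fixed countable atlas. By (2.2) and Lemma 3, there are ideals $I_i\subset\mathcal O_{P_i}$ of colength $j_i$ such that both components $h$ of $q_s$ satisfy
$$h_y\in I_i,\qquad h_x(P_i)=0.\tag{4.1}$$

The map $h\mapsto(h_y\bmod I_i,\ h_x(P_i))$ is surjective and depends only on the $j_i$-jet of $h$. So for fixed data $(P_i,I_i)$, the conditions (4.1) impose $\sum(2j_i+2)$ independent affine equations on $s$. By Briançon's theorem the data depend on $\sum(j_i+1)$ parameters. The codimension is therefore at least $\sum(j_i+1)\ge j+1$, which proves the Claim.

The form $p\,dq_s-p\,dq$ is linear in $s$. Applying Lemma 2 to each of its coefficients gives
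$$p\,dq_s-p\,dq=\alpha\cdot a(s)+Mu',$$
where $a$ and $u'$ vanish at $s=0$. Define
$$X=\{(s,k)\in S\times\mathbb C^r:\ A(s)k=a(s)\}.$$
For $(s,k)\in X$ write $u'+u_k=(\pi,\zeta)$. By (2.3), $M(\pi,\zeta)=p\,dq_s-p\,dq$, that is,
$$(p+\pi)\,dq_s=p\,dq+d\zeta.\tag{4.2}$$
Thus $X$ parametrises isotropic maps $(q_s,p+\pi)$ on $U$, or Legendrian maps $(q_s,p+\pi,z+\zeta)$. The point $(0,0)\in X$ gives the original map.

The set $X$ is defined by $d$ equations, so all its components have dimension at least $\dim S+r-d$. By the Claim, the part of $X$ over $S_j$, for $j\ge1$, has dimension at most
$$(\dim S-j-1)+(r-d+j)=\dim S+r-d-1.$$
Hence the part of $X$ over the open set $\{c=0\}$ is dense in $X$. That part is an affine bundle over $\{c=0\}$. **So $q_s$ is excellent for almost every point of every component of $X$.**

Choose such a point close to $(0,0)$. Approximate $(\pi,\zeta)$ near $K$ by some $\tilde u\in\mathcal O(\Sigma)^3$. With $G$ a global right inverse of $M$ for $q_s$, replace $\tilde u$ by
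$$\tilde u+G(p\,dq_s-p\,dq-M\tilde u).$$
This solves (4.2) on all of $\Sigma$ and is still close to $(\pi,\zeta)$ on $K$. Lemma 5 completes the proof of Theorem A. ∎

### 4.4. Proof of Theorem B

If the frontal $(q,z)$ is finite, then $q$ is finite, because $z$ is constant on any curve contracted by $q$.

If a finite isotropic germ is given, the projectivised tangent cone of its image is a curve in $\mathbb P^3$. The Lagrangian planes meeting this curve form a family of dimension at most two, while the Lagrangian Grassmannian has dimension three. So after a linear symplectic change, $q$ is again finite.

Carry out §4.3 on small balls. Represent a component of $(X,0)$ as a finite cover of a ball, and lift a general line through its centre. This gives an arc $(s(t),k(t))$ in $X$ through $0$ such that $q_{s(t)}$ is excellent for almost every $t$.

The rank-zero locus is finite over the parameter disc. After shrinking the disc, it therefore lies over $t=0$. Lemma 1 and the Nullstellensatz give a holomorphic family $G_t$ with $M_tG_t=t^l\,\mathrm{id}$ for some $l$. Add
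$$t\,(t^l-G_tM_t)v$$
to the family (4.2). For $t\ne0$ this term is $t^{l+1}\Pi_tv$. By Lemma 5 and Baire's theorem, a single $v$ satisfies the transversality conditions of that lemma for a countable dense set of excellent parameters $t$.

Excellence and those transversality conditions are finitely many constructible conditions on jets at no more than four points. So the tuples $(P_1,\dots,P_l,t)$ where one of them fails form, locally, a finite union of differences of analytic sets. On each irreducible piece the function $t$ is constant or open, and the dense set of good parameters excludes the second case. Hence only finitely many small $t$ are bad on a smaller closed ball. ∎

**Remark.** For a real-analytic germ, $X$ is defined over $\mathbb R$. But a dimension count does not show that the real points over $\{c=0\}$ are dense in $X(\mathbb R)$. This is where the argument stops for real surfaces.

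## 5. Proof of Theorem C

We first take $n=3$. The main difficulty is to keep the persistent singular point real, since it could split into complex conjugate points. Lemma 7 controls this.

### 5.1. Two counts in jet space

Codimensions in this subsection refer to $m$-jets at a fixed source point, with $m\ge9$.

**Lemma 6.** *The jets with zero linear part whose three quadratic parts span a line form a manifold of codimension $19$. On it, $c^{(m)}\ge20$.*

*Proof.* The codimension is $9+2\cdot5=19$. After a linear change of the target, $q_1\in\mathfrak m^2$ and $q_2,q_3\in\mathfrak m^3$.

The space $\Omega^1/\mathfrak m^6\Omega^1$ has dimension $168$. The image of $M$ in it depends only on
$$z\in\mathfrak m/\mathfrak m^7,\qquad p_1\in\mathcal O/\mathfrak m^5,\qquad p_2,p_3\in\mathcal O/\mathfrak m^4,$$
that is, on $83+35+20+20=158$ parameters. The ten functions
$$z=q_1,\ q_2,\ q_3,\ q_1^2,\ q_1q_2,\ q_1q_3,\ q_1^3,\ q_2^2,\ q_2q_3,\ q_3^2$$
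give elements of the kernel. They are independent when the leading forms of the $q_i$ are algebraically independent of degrees $2,3,3$. So $c^{(6)}\ge168-148=20$ for a general such jet, and for all of them by semicontinuity. ∎

**Lemma 7.** *The complex jets of corank exactly two with $c^{(m)}\ge i\geq1$ have codimension at least $\min(i,8)+3$.*

*Proof.* We may assume $i\le8$. Using one component as a coordinate, we may also assume $q=(q_1,q_2,\tau)$. Corank two means that the $x$- and $y$-derivatives of $q_1$ and $q_2$ vanish at $0$.

Suppose first that both Hessians in $(x,y)$ vanish. These jets form a linear space of codimension $10$. It contains $q_1=\tau y+x^3$, $q_2=y^3-3x^2y$. For this germ the ideal of Lemma 3 is $(\tau,\ y^2-x^2,\ x^2y)$, of colength $6$. So within this case the condition $c^{(m)}\ge7$ has total codimension at least $11$, as required.

Otherwise, after one of finitely many linear changes, $\partial_y^2q_1(0)\ne0$. The vanishing of $\partial_xq_1$ and $\partial_yq_1$ at $0$ imposes two conditions on $q_1$. Fix such a $q_1$, and change $y$ so that $\partial_yq_1$ vanishes on $y=0$. The ideal of Lemma 3 is then $(y,a,b)$, where
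$$a=\partial_yq_2\big|_{y=0},\qquad b=\Big(\partial_xq_2-\frac{\partial_xq_1}{\partial_y^2q_1}\,\partial_y^2q_2\Big)\Big|_{y=0}.$$
The linear map $q_2\mapsto(a,b)$ is onto $\mathbb C\{x,\tau\}^2$. By Briançon's theorem, the pairs lying in some ideal of colength $i$ have codimension at least $2i-(i-1)$. The total codimension is at least $i+3$. ∎

### 5.2. Choice of a stratum

We use the following facts about map germs in the nice dimensions $(3,3)$; see [W, MN].

- Every jet extends to a finitely $\mathcal A$-determined polynomial germ.
- The complexification of such a germ is finite and is stable off the origin. In particular it has corank at most one there.
- Adding all polynomial maps of sufficiently high bounded degree gives a versal unfolding, and versality holds at nearby points and parameters.
- Every smooth unfolding is induced from a versal one, up to smooth families of source and target diffeomorphisms starting at the identity.

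Choose a real polynomial finitely determined germ $Q=(q_1,q_2,q_3)$ such that $q_1$ has a Morse critical point at $0$ and $q_2,q_3\in\mathfrak m^3$. Let $\mu$ be its multiplicity, $d_0=c(Q,0)$ and $m=\mu d_0$. Let $Q_s=Q+s$ be a versal polynomial family that realises all $m$-jets at any $d_0$ points.

Take small complex balls $U$ and $S$, with real parts $U_{\mathbb R}$ and $S_{\mathbb R}$. Lemma 2 applies, and $c=c^{(m)}$ throughout by (2.2). The first component of $Q_s$ has exactly one critical point in $U$, and this point is real when $s$ is real. Hence:

**(5.1)** For real $s$, every non-real point of $U$ has corank at most two for $Q_s$.

The $m$-jets of $Q_s$ at $P$, for real $(P,s)$, form an open semialgebraic subset $\mathcal J$ of real jet space. Let $j\ge1$ be minimal such that $\{c^{(m)}\ge j\}$ has codimension at most $j+2$ in $\mathcal J$. Lemma 6 gives $j\le17$. The semialgebraic set
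$$\widetilde W=\{(P,s)\in U_{\mathbb R}\times S_{\mathbb R}:\ c(Q_s,P)\ge j\}$$
has dimension at least $\dim S-j+1$, and its projection to $S_{\mathbb R}$ has finite fibres.

Recentre at a general point of a top-dimensional stratum of $\widetilde W$, and shrink $U$ and $S$. We may then assume:

- $\widetilde W$ is the graph of an analytic map $s\mapsto P(s)$ over an analytic submanifold $W\subset S_{\mathbb R}$ of codimension $w\le j-1\le16$;
- $c(Q_s,P(s))$ has a constant value $d\ge j$ on $W$, so that $d>w$;
- for $s$ in the complexification $W_{\mathbb C}$, the point $P(s)$ is the only point of corank at least two in $U$.

To arrange the last property, choose the centre where the length at $P(s)$ of the scheme of $2\times2$ minors of $dQ_s$ is locally constant on $W$. This length is at least as large on $W_{\mathbb C}$, and upper semicontinuity of the total length excludes other points.

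**Lemma 8.** *If $s\in W$, every smooth isotropic germ $(Q_s,p)$ has corank at least two at $P(s)$.*

*Proof.* Let $dz=p\,dQ_s$. Along $W$, the map induced by $M$ on jets at $P(s)$, with values in $\Omega^1/\mathfrak m^m\Omega^1$, has cokernel of constant dimension $d$. Its derivative along any $\dot s\in T_sW$ therefore sends its kernel into its image. Applied to the jet of $(p,z)$, this says that
$$p\,d(\dot s+\partial_vQ_s)=0\quad\text{in }C(Q_s,P(s)),\qquad v=dP(\dot s).$$
Differentiating $dz=p\,dQ_s$ along $v$ shows that $p\,d(\partial_vQ_s)$ has zero class. Hence $\dot s\,dp\equiv-p\,d\dot s$ has zero class too.

If the corank were at most one, then by (2.1) the map $\dot s\mapsto[\dot s\,dp]$ would have rank $d$ on $T_sS_{\mathbb R}$. Since it vanishes on $T_sW$, we would get $w\ge d$, a contradiction. ∎

### 5.3. Real rigidity

Apply Lemma 2 to the recentred family, choosing $\alpha$, $A$ and $u_k$ real. The matrix $A$ has $d$ rows and vanishes on $W$. Let
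$$X=\{(s,k)\in S_{\mathbb R}\times\mathbb R^r:\ A(s)k=0\}\supset W\times\mathbb R^r.$$
Its fibre over $s$ has dimension $r-d+c(s)$.

Partition $S_{\mathbb R}\setminus W$ according to the positive values $i_1,i_2,\dots$ of $c$ at real points and $i'_1,i'_2,\dots$ at conjugate pairs of non-real points. Each $i_a$ is less than $j$. Use the minimality of $j$ at the real points, and (5.1) with Lemma 7 at the others. The jets at these points vary independently, so the corresponding piece has real codimension
$$\gamma\ge\sum i_a+2\sum\min(i'_b,8).$$

If every $i'_b\le8$, then $c(s)-\gamma\le0<d-w$. Otherwise $\gamma\ge16\ge w$, while $c(s)\le d$. In both cases $c(s)-\gamma\le d-w$. It follows that
$$\dim\big(X\setminus(W\times\mathbb R^r)\big)\le\dim(W\times\mathbb R^r).$$

The frontier of a semianalytic set has smaller dimension than the set [BM]. So there is a point $(s_0,k_0)\in W\times\mathbb R^r$ near which $X=W\times\mathbb R^r$. By the Łojasiewicz inequality [BM], there is an integer $\theta$ such that, near that point,
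$$|A(s)k|\ge\operatorname{dist}(s,W)^\theta.\tag{5.2}$$

Write $u=(p,z)=u_{k_0}(\cdot,s_0)$. We take $F=(Q_{s_0},p)$ on a small closed ball about $P(s_0)$. It is isotropic by (2.3).

### 5.4. Smooth perturbations

Suppose that smooth isotropic maps $F_\nu$, of corank at most one everywhere, converge to $F$ in $C^\infty$.

Pass to a rapidly convergent subsequence. Interpolating with bump functions in $t$, we can place their $q$-components at the times $t=1/\nu$ in a smooth unfolding of $Q_{s_0}$. Apply versality, and lift the target diffeomorphisms to the cotangent bundle. On a fixed neighbourhood of $P(s_0)$ we may then assume
$$F_\nu=(Q_{s_\nu},p_\nu),\qquad s_\nu\to s_0,\qquad u_\nu=(p_\nu,z_\nu)\to u\ \text{ in }C^\infty,\qquad Mu_\nu=0.$$
By Lemma 8, $\delta_\nu=\operatorname{dist}(s_\nu,W)$ is positive, and it tends to $0$.

Extend $P(s)$ analytically to $S$, and use source coordinates centred at $P(s)$. Let $I$ be the ideal of $W$ in the ring $\mathcal O_{S,s_0}$ of real-analytic germs, and put $R=\mathcal O_{S,s_0}/I^{\theta+1}$.

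Over $W_{\mathbb C}$, the ideal $\mathcal K$ from the proof of Lemma 2 vanishes only at $P(s)$. By the Nullstellensatz, $\mathcal K+I^{\theta+1}$ contains all monomials of some degree $l$ in the source coordinates. Hence $\mathcal C_{s_0}\otimes R$ is the cokernel of the map
$$\overline M:E_1\to E_0$$
that $M$ induces from $l$-jets of $(p,z)$ to $(l-1)$-jets of forms. Here $E_0$ and $E_1$ are free $R$-modules of finite rank.

The jets of $\alpha$ and $u_k$ define maps $\bar\alpha:R^d\to E_0$ and $\iota:R^r\to E_1$, and (2.3) gives $\overline M\iota=\bar\alpha A$. The $\alpha_i$ are minimal generators of the cokernel, so they extend to a basis of $E_0$. We can therefore choose $\rho:E_0\to R^d$ inducing the identity on cokernels, with $\rho\bar\alpha=\mathrm{id}$. Then
$$\rho\overline M=A\kappa\quad\text{for some }\kappa:E_1\to R^r,\qquad\text{and so}\qquad A\kappa\iota=A.$$

Lift $\rho$ and $\kappa$ to analytic matrices in $s$. Both identities then hold up to $O(\operatorname{dist}(s,W)^{\theta+1})$. Let $\bar u_\nu$ be the $l$-jet of $u_\nu$ at $P(s_\nu)$, and put
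$$k_\nu=k_0+\kappa(s_\nu)\big(\bar u_\nu-\iota(s_\nu)k_0\big).$$
Then $k_\nu\to k_0$. Since $\overline M(s_\nu)\bar u_\nu=0$, the two identities give
$$|A(s_\nu)k_\nu|=O(\delta_\nu^{\theta+1}).$$
This contradicts (5.2), and proves Theorem C for $n=3$.

For $n>3$, take the product of $F$ with the zero section of $T^*\mathbb R^{n-3}$. Restrict a nearby isotropic map to the slice $q_4=\dots=q_n=0$, and keep its first three pairs of components. The result is an isotropic map close to $F$, so somewhere its differential has a kernel of dimension at least two. For $v$ in that kernel, isotropy gives $\sum_{i\ge4}dp_i(v)\,dq_i=0$. Thus $dp_i(v)=0$ for all $i\ge4$, and $v$ lies in the kernel of the full map. ∎

**Remark.** The argument of §§5.2–5.4 also works over $\mathbb C$ for holomorphic deformations, and Lemma 7 is then unnecessary. It gives a finite isotropic germ $(\mathbb C^3,0)\to\mathbb C^6$ that cannot be deformed to maps of corank at most one. So Theorem B has no analogue in dimension three.

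## References

[AFL] A. Alarcón, F. Forstnerič, F. J. López, *Holomorphic Legendrian curves*, arXiv:1607.00634.

[AGV] V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko, *Singularities of Differentiable Maps I*, Birkhäuser, 1985.

[B] J. Briançon, *Description de $\mathrm{Hilb}^n\,\mathbb C\{x,y\}$*, Invent. Math. 41 (1977).

[BM] E. Bierstone, P. Milman, *Semianalytic and subanalytic sets*, Publ. Math. IHÉS 67 (1988).

[ES] P. Etingof, T. Schedler, *Poisson traces and D-modules on Poisson varieties*, Geom. Funct. Anal. 20 (2010).

[Gi] A. B. Givental, *Lagrangian imbeddings of surfaces and unfolded Whitney umbrella*, Funct. Anal. Appl. 20 (1986).

[Gr] M. Gromov, *Partial Differential Relations*, Springer, 1986.

[I1] G. Ishikawa, *The local model of an isotropic map-germ arising from one-dimensional symplectic reduction*, Math. Proc. Cambridge Philos. Soc. 111 (1992), 103–112.

[I2] G. Ishikawa, *Symplectic and Lagrange stabilities of open Whitney umbrellas*, Invent. Math. 126 (1996).

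[I3] G. Ishikawa, *Infinitesimal deformations and stabilities of singular Legendre submanifolds*, arXiv:math/0311182.

[MN] D. Mond, J. J. Nuño-Ballesteros, *Singularities of Mappings*, Springer, 2020.

[MNO1] C. Muñoz-Cabello, J. J. Nuño-Ballesteros, R. Oset Sinha, *Singularities of frontal surfaces*, arXiv:2205.02097.

[MNO2] C. Muñoz-Cabello, J. J. Nuño-Ballesteros, R. Oset Sinha, *Deformations of corank 1 frontals*, arXiv:2302.13621.

[S] K. Saji, *Criteria for $D_4$ singularities of wave fronts*, arXiv:0906.5270.

[W] C. T. C. Wall, *Finite determinacy of smooth map-germs*, Bull. London Math. Soc. 13 (1981).
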